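# Hörmander's theorem, small balls and Itô's formula for Hermite processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Hörmander's theorem for differential equations driven by Hermite processes of any order: the solution has a smooth density wherever the bracket condition holds. Unlike in the Gaussian case, the condition at the starting point alone does not give smoothness. The proof rests on a conditional independence property of Hermite increments. The same property gives local nondeterminism, continuous local times, small ball estimates of sharp order, Chung's law, and an Itô formula for all tempered distributions.

## 1. Introduction

Fix an integer $q\ge1$ and $H\in(\frac12,1)$. Put
$$\beta=2(1-H)/q,\qquad K(u)=c_0|u|^{-\beta},\qquad q!\,c_0^q=H(2H-1).$$
Let $\kappa^\circ_s(x)=c(s-x)_+^{-(1+\beta)/2}$, normalized so that $\int\kappa_s^\circ\kappa_u^\circ\,dx=K(s-u)$. With $\mathcal I_j$ the multiple Wiener–Itô integral, set
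$$Z^{(j)}_t=\mathcal I_j\Big(\int_0^t(\kappa_s^\circ)^{\otimes j}ds\Big)\quad(1\le j\le q),\qquad Z^{(0)}_t=t. \tag{1}$$
Then $Z=Z^{(q)}$ is the *Hermite process*. It is $H$-self-similar with stationary increments, and $\mathbb EZ_1^2=1$. It is fractional Brownian motion (fBm) for $q=1$ and the Rosenblatt process for $q=2$.

For a path $z$ and $I=[s,t]$, write $z(I)=z_t-z_s$. Let $\|z\|_{\gamma;I}$ be the $\gamma$-Hölder seminorm on $I$; for $\gamma=0$ this is the oscillation.

### Previous results

For fBm, Hörmander's theorem is due to Baudoin and Hairer [5]; see [7] for other Gaussian drivers. Small ball estimates and Chung's law are in [16, 20]. Bender [6] proved Itô's formula for tempered distributions. For $q\ge2$, the best results I know of are the following.

* **Equations.** Loosveldt, Nachit and Nourdin [18] proved that Hermite-driven equations have a density under ellipticity.
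* **Finite-dimensional laws.** These are absolutely continuous [19]. Moldavskaya [21] proved that they have Schwartz densities for every $q$.
* **Paths.** Kerchev, Nourdin, Saksman and Viitasaari [15] obtained jointly continuous local times for $q=2$ by spectral methods. Ayache [3] obtained lower bounds on local oscillations for all $q$.
* **Itô's formula.** For $q=2$, Arras [1] proved a white noise formula for certain entire functions. Formulas for sufficiently smooth functions followed in [2, 8]. Čoupek, Duncan and Pasik-Duncan [8, §6] predicted a formula for general $q$, involving lower-order Hermite processes and $q+1$ derivatives.

### New results

Let $Z^1,\dots,Z^m$ be independent Hermite processes with arbitrary parameters $(q_i,H_i)$. Let $V_0,\dots,V_m$ be $C^\infty$ vector fields on $\mathbb R^d$, with no growth condition. Consider the Young equation
$$dX_t=V_0(X_t)\,dt+\sum_{i=1}^mV_i(X_t)\,dZ^i_t,\qquad X_0=x_0, \tag{2}$$
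with lifetime $\zeta$. Put $\mu_T(A)=\mathbb P(T<\zeta,\ X_T\in A)$. Define
$$\mathcal V_0=\{V_1,\dots,V_m\},\qquad \mathcal V_{j+1}=\mathcal V_j\cup\{[V_i,V]:0\le i\le m,\ V\in\mathcal V_j\}.$$
Let $\mathcal U$ be the open set of points at which $\bigcup_j\mathcal V_j$ spans $\mathbb R^d$.

**Theorem A (Hörmander's theorem).** *Let $T>0$.*

1. *The measure $\mu_T$ has a $C^\infty$ density on $\mathcal U$.*
2. *If $x_0\in\mathcal U$, then $\mu_T$ is absolutely continuous on $\mathbb R^d$.*
3. *The density in part 2 need not be smooth outside $\mathcal U$. For $dX=-\sin X\,dZ$ and $x_0=\pi/2$, it is not $C^\infty$ on $\mathbb R$ if $q\ge2$, and it is unbounded if $q\ge3$.*

To my knowledge, part 1 is new even for elliptic systems driven by Rosenblatt processes. Part 3 contrasts with fBm, where for such bounded fields $x_0\in\mathcal U$ gives smoothness everywhere [5].

**Theorem B (local nondeterminism).** *There is $c=c(q,H)>0$ such that, for all $n$, all non-overlapping intervals $J_1,\dots,J_n$ and all $\xi\in\mathbb R^n$,*
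$$\Big|\mathbb E\exp\Big(\mathrm i\sum_j\xi_jZ(J_j)\Big)\Big|\le\exp\Big(-\sum_j\big\lfloor c|J_j||\xi_j|^{1/H}\big\rfloor\Big). \tag{3}$$
*In particular, the finite-dimensional densities of $Z$ extend to entire functions.*

*If $Hd<1$, a vector of $d$ independent copies of $Z$ has a jointly continuous local time. It is locally Hölder of every order below $1-Hd$ in time, and of every order below $\min\{1,\frac12(\frac1H-d)\}$ in space.*

**Theorem C (small balls).** *Let $0\le\gamma<H$. There are $c,C>0$ such that, for every Lipschitz $f$ and all $\varepsilon\le\varepsilon_0(f)$,*
$$\exp\big(-C\varepsilon^{-1/(H-\gamma)}\big)\le\mathbb P\big(\|Z-f\|_{\gamma;[0,1]}\le\varepsilon\big)\le\exp\big(-c\,\varepsilon^{-1/(H-\gamma)}\big). \tag{4}$$
*Moreover, there is a constant $c_*\in(0,\infty)$ such that almost surely*
$$\liminf_{t\downarrow0}\Big(\frac{\log\log(1/t)}{t}\Big)^{H}\sup_{s\le t}|Z_s|=c_*. \tag{5}$$

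The solution map of (2) is continuous in Hölder norms of order above $\frac12$, so (4) gives the Stroock–Varadhan support theorem. For $C_b^\infty$ fields, the support of $X$ in $C([0,T];\mathbb R^d)$ is the closure of the set of solutions driven by Lipschitz controls.

The last result uses the white noise setting of [1]: Hida distributions $(S)^*$, the $S$-transform, the Wick product $\diamond$ and Pettis integrals. The noise $\dot Z^{(j)}_t\in(S)^*$ has $S$-transform $h\mapsto(\int\kappa^\circ_th)^j$. For $1\le j\le q$, define the Wiener integrals
$$\Lambda^j_t=\frac{q!}{(q-j)!}\int_0^tK(t-u)^j\,dZ^{(q-j)}_u .$$
Let $\Pi_j$ be the set of partitions of $\{1,\dots,j\}$, with $\Pi_0=\{\varnothing\}$.

**Theorem D (Itô's formula).** *For every tempered distribution $F$ and $0<t_0<t_1$, we have in $(S)^*$*
$$F(Z_{t_1})-F(Z_{t_0})=\sum_{j=0}^q\binom qj\sum_{\pi\in\Pi_j}\int_{t_0}^{t_1}\Big(F^{(1+|\pi|)}(Z_t)\prod_{B\in\pi}\Lambda_t^{|B|}\Big)\diamond\dot Z^{(q-j)}_t\,dt. \tag{6}$$
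*Compositions with distributions are understood in Watanabe's sense.*

### Method

The main new tool is Lemma 1. After a suitable conditioning, the increments of $Z$ over any given non-overlapping intervals become independent. Each is a polynomial in one Gaussian variable, with a deterministic leading coefficient.

The Gaussian proofs of Hörmander's theorem use all moments of the Jacobian. Here these can be infinite: for the equation in Theorem A(3), the Jacobian at $\pi$ is $e^{Z_T}$. We avoid them by a finite-dimensional argument on a short terminal time window.

Several ideas are borrowed. White noise on a time–scale half-plane is standard in multiplicative chaos [4]. Conditioning on all but finitely many Gaussian coordinates is the stratification method [9]. Frequency-dependent terminal windows appear in [10]. Lemma 2 adapts the deterministic Norris lemma of Hairer and Pillai [12].

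## 2. Conditionally independent increments

We use two standard facts.

**(K)** Suppose a process $A$ lies in a Wiener chaos of order at most $q$, and $\mathbb EA(I')^2\le b^2|I'|^{2\alpha}$ for all intervals $I'\subset I$, where $0<\alpha\le1$. By hypercontractivity and Kolmogorov's criterion, $A$ has a continuous version with
$$\mathbb E\|A\|_{\gamma;I}^p\le C\,b^p|I|^{p(\alpha-\gamma)}\qquad(0\le\gamma<\alpha,\ p\ge1).$$
Here $C$ depends only on $p,q,\alpha,\gamma$.

**(P)** Let $g$ be standard normal. Let $P$ be a real polynomial of degree $j\ge1$ with leading coefficient $b$. Then
$$\mathbb P(|P(g)|\le\varepsilon)\le C_j(\varepsilon/|b|)^{1/j},\qquad|\mathbb Ee^{\mathrm iP(g)}|\le C_j|b|^{-1/j}.$$
For the first bound, $g$ must lie within $(\varepsilon/|b|)^{1/j}$ of a complex root of $P$. The second is van der Corput's lemma, since the Gaussian density is a mixture of indicators of intervals.

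### A representation on the half-plane

Let $W$ be white noise on $\mathbb R\times(0,\infty)$. Fix a nonzero $\phi\in C_c^\infty(0,1)$ with $\phi\ge0$, and put
$$\kappa_s(x,r)=r^{-1-\beta/2}\phi\big((s-x)/r\big),\qquad \rho(v)=\int\phi(y)\phi(y+v)\,dy.$$
After multiplying $\phi$ by a constant,
$$\langle\kappa_s,\kappa_u\rangle=\int_0^\infty r^{-1-\beta}\rho\big((s-u)/r\big)\,dr=K(s-u)\qquad(s\ne u). \tag{7}$$

Replacing $\kappa^\circ$ by $\kappa$ in (1) does not change the law of $Z$. Indeed, the averages $\kappa_s^\delta=\delta^{-1}\int_s^{s+\delta}\kappa_v\,dv$ belong to $L^2$ and have the same inner products as the corresponding averages of $\kappa^\circ$. This gives an isometry between the two closed spans. The averaged covariances are bounded by $CK$, and $q\beta<1$. So dominated convergence gives
$$\int_0^t(\kappa_s^\delta)^{\otimes q}ds\longrightarrow\int_0^t\kappa_s^{\otimes q}ds\quad\text{in }L^2,$$
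and likewise for $\kappa^\circ$. The isometry therefore identifies the two processes and their Malliavin derivatives. We use $\kappa$ until Section 6.

For $I=[t,t+\ell]$, let $e_I$ be the $L^2$-normalized indicator of the box
$$(t,t+\ell/2)\times(\ell/4,\ell/2).$$
Non-overlapping intervals give orthonormal vectors. Since $\kappa_s(x,r)=0$ unless $x<s<x+r$, scaling gives
$$\psi_I(s):=\langle\kappa_s,e_I\rangle=\ell^{-\beta/2}\psi\big((s-t)/\ell\big),$$
where $\psi\ge0$ is a fixed nonzero smooth function supported in $(0,1)$. Thus $\psi_I$ vanishes outside $I$, and
$$\int\psi_I^q=a|I|^H,\qquad a:=\int\psi^q>0.$$
Write $\mathrm{He}_l$ for the monic Hermite polynomials.

**Lemma 1.** *Let $I_1,\dots,I_n\subset[0,\infty)$ be non-overlapping compact intervals. Put*
$$g_k=W(e_{I_k}),\qquad\mathcal G=\sigma\big(W(h):h\perp e_{I_1},\dots,e_{I_n}\big).$$
*The $g_k$ are independent standard normal variables, independent of $\mathcal G$, and*
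$$Z_t=A^0_t+\sum_{k=1}^n\sum_{l=1}^q\mathrm{He}_l(g_k)A_t^{k,l}. \tag{8}$$
*The coefficient processes have the following properties.*

* *They are continuous and $\mathcal G$-measurable, and satisfy the hypothesis of (K) with $b=1$, $\alpha=H$.*
* *$A^{k,l}$ vanishes to the left of $I_k$ and is constant to its right.*
* *$A^0$ and the $A^{k,l}$ with $l<q$ are centered, while $A^{k,q}(I_k)=a|I_k|^H$.*

*Consequently $Z(I_k)=P_k(g_k)$, where $P_k$ is a $\mathcal G$-measurable polynomial of degree $q$ with leading coefficient $a|I_k|^H$. Increments over intervals that overlap no $I_k$ are $\mathcal G$-measurable.*

*Proof.* Write $\kappa_s=\kappa_s^\perp+\sum_k\psi_{I_k}(s)e_{I_k}$. Then $\langle\kappa_s^\perp,e_{I_k}\rangle=0$ for all $k$. For each $s$, at most one term of the sum is nonzero.

Expand $\kappa_s^{\otimes q}$ and apply the product formula for multiple integrals. All contractions between $\kappa_s^\perp$ and $e_{I_k}$ vanish. This gives (8) with
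$$A_t^0=\mathcal I_q\Big(\int_0^t(\kappa_s^\perp)^{\otimes q}ds\Big),\qquad A_t^{k,l}=\binom ql\mathcal I_{q-l}\Big(\int_0^t\psi_{I_k}(s)^l(\kappa_s^\perp)^{\otimes(q-l)}ds\Big).$$
These kernels are square integrable because $\langle|\kappa_s^\perp|,|\kappa_u^\perp|\rangle\le K(s-u)+\text{const}$. They are orthogonal to every $e_{I_k}$ in each variable, so their integrals are $\mathcal G$-measurable.

The terms of (8) are orthogonal, so for every interval $I$,
$$\mathbb EA^0(I)^2+\sum_{k,l}l!\,\mathbb EA^{k,l}(I)^2=|I|^{2H}.$$
Hence (K) applies. The other assertions follow from the formulas. ∎

## 3. Proof of Theorem B and the upper bound in (4)

Split $J_j$ into $n_j=\lfloor c|J_j||\xi_j|^{1/H}\rfloor$ equal pieces, omitting $J_j$ if $n_j=0$. Apply Lemma 1 to all the pieces together.

Given $\mathcal G$, the omitted increments are constants and the increments over the pieces are independent. For a piece $I_k\subset J_j$, the leading coefficient of $\xi_jP_k$ has modulus at least $ac^{-H}$. For small $c$, (P) bounds the modulus of each conditional characteristic function by $e^{-1}$. This proves (3). Since $1/H>1$, Fourier inversion gives entire densities.

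For local times, let $\mathbf Z$ be the $d$-dimensional process. Take $\eta\in[0,1]$ with $H(d+2\eta)<1$, and times $0=t_0<t_1<\dots<t_n\le T$. Substitute $\xi_j=u_j+\dots+u_n$, and note that $\prod_j(1+|u_j|)\le\prod_j(1+|\xi_j|)^2$. By (3),
$$\int_{\mathbb R^{nd}}\prod_j(1+|u_j|)^\eta\,\big|\mathbb Ee^{\mathrm i\sum_j u_j\cdot\mathbf Z_{t_j}}\big|\,du\le C^n\prod_j(t_j-t_{j-1})^{-H(d+2\eta)}.$$
The integral of the right side over ordered times in an interval $I\subset[0,T]$ is at most $C_n|I|^{n(1-H(d+2\eta))}$.

This is Berman's Fourier criterion; see [11]. The local time $L(x,I)$ exists and is the inverse Fourier transform of $\int_Ie^{\mathrm iu\cdot\mathbf Z_s}ds$. For even $n$, using $|e^{\mathrm iu\cdot x}-e^{\mathrm iu\cdot y}|\le2|u|^\eta|x-y|^\eta$, we get
$$\|L(x,I)\|_{L^n}\le C_n|I|^{1-Hd},\qquad\|L(x,I)-L(y,I)\|_{L^n}\le C_n|x-y|^\eta .$$
Kolmogorov's criterion completes the proof of Theorem B. ∎

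Next, for every deterministic function $f$, every interval $I$ and $0\le\gamma<H$,
$$\mathbb P(\|Z-f\|_{\gamma;I}\le\varepsilon)\le\exp\big(-\lfloor c|I|\varepsilon^{-1/(H-\gamma)}\rfloor\big). \tag{9}$$
To see this, split $I$ into $\lfloor c|I|\varepsilon^{-1/(H-\gamma)}\rfloor$ pieces of equal length $\ell$. The event forces $|P_k(g_k)-f(I_k)|\le\varepsilon\ell^\gamma$ for every $k$. These events are independent given $\mathcal G$. Since $\varepsilon\ell^{\gamma-H}\le c^{H-\gamma}$, (P) bounds each conditional probability by $e^{-1}$ when $c$ is small. This proves (9), and hence the upper bound in (4).

## 4. Proof of Theorem A

In this section $Z=(Z^1,\dots,Z^m)$. Fix
$$\tfrac12<\gamma<\min_iH_i,\qquad\max_iH_i<\theta<1,\qquad\sigma=\tfrac12(1-\theta)\big(1-\tfrac1{2\gamma}\big)\in(0,\tfrac18).$$

We use Young's inequality,
$$\Big|\int_s^tu\,dz-u_s(z_t-z_s)\Big|\le C\|u\|_\gamma\|z\|_\gamma|t-s|^{2\gamma},$$
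and the following standard facts about Young equations [17, 22].

**(Y)** Let the fields be smooth and compactly supported, and let $J$ be an interval of length at most 1. The terminal value of the solution on $J$ is a smooth function of the driver $z\in C^\gamma(J)$. Its derivative in the direction $w$ is $\sum_i\int_JY_sV_i(X_s)\,dw_s^i$, where $Y_s$ is the Jacobian of the flow from $s$ to the terminal time. For $\|z\|_{\gamma;J}\le2$, the following are bounded uniformly in $J$, $z$ and the starting point: the Fréchet derivatives of each fixed positive order, $\|X\|_{\gamma;J}$, and $\sup_J|Y|+\|Y\|_{\gamma;J}$.

### 4.1 A deterministic lemma

Call $z:J\to\mathbb R^m$ *$h$-rough* if $J$ is a union of intervals $I$ of length $h$ such that $\|\nu\cdot z\|_{0;I}\ge h^\theta$ for all unit vectors $\nu$.

**Lemma 2.** *Let $z$ be $h$-rough on $J$, with $\|z\|_{\gamma;J}\le1$ and $h^\sigma\le|J|\le1$. Suppose that*
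$$dy=u^0dt+\sum_{i=1}^mu^idz^i,\qquad\sup_J|u^i|+\|u^i\|_{\gamma;J}\le M\quad(0\le i\le m).$$
*If $\sup_J|y|\le h$ and $h$ is small enough in terms of $M,m,\gamma,\theta$, then $\sup_J|u^i|\le h^\sigma$ for $0\le i\le m$.*

*Proof.* Put $u=(u^1,\dots,u^m)$ and fix $s\in J$. Roughness gives an interval $I'$, inside an interval of length $h$ containing $s$, with $|u_s\cdot z(I')|\ge|u_s|h^\theta$. Young's inequality gives
$$y(I')=u_s\cdot z(I')+O(h+h^{2\gamma}).$$
Hence $|u_s|\le Ch^{1-\theta}$.

Now take $I\subset J$ containing $s$, of length $\tau=h^{(1-\theta)/(2\gamma)}\le h^\sigma$. Then
$$y(I)=u_s^0\tau+O(h^{1-\theta}+\tau^{2\gamma}).$$
So $|u^0_s|\le Ch^{1-\theta}/\tau=Ch^{2\sigma}$. Both bounds are below $h^\sigma$ for small $h$. ∎

### 4.2 The main estimate

Let $\chi\in C_c^\infty(\mathcal U)$ with $0\le\chi\le1$, and let $\mathcal Z_T$ be the σ-field generated by $(Z_t-Z_T)_{t\ge T}$. We prove that for every $N$, as $|\xi|\to\infty$,
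$$\mathbb E\Big|\mathbb E\big[1_{T<\zeta}\,\chi(X_T)e^{\mathrm i\xi\cdot X_T}\,\big|\,\mathcal Z_T\big]\Big|=O(|\xi|^{-N}). \tag{10}$$

By compactness, there are $j_0\ge1$ and $c_1>0$ such that
$$\max_{V\in\mathcal V_{j_0}}|v\cdot V(p)|\ge c_1\qquad(p\in\operatorname{supp}\chi,\ |v|=1). \tag{11}$$
Put
$$\varepsilon=|\xi|^{-1/7},\quad v=\xi/|\xi|,\quad h_j=\varepsilon^{\sigma^{j+1}},\quad n=\lceil h_{j_0}/\varepsilon\rceil,\quad\delta=n\varepsilon .$$
Then $h_{j_0}\le\delta\le2h_{j_0}$. Throughout, $\varepsilon$ is small and constants do not depend on $\xi$. An event is *overwhelming* if its complement has probability $O(\varepsilon^N)$ for every $N$.

Split $J=[T-\delta,T]$ into intervals $I_1,\dots,I_n$ of length $\varepsilon$, and apply Lemma 1 to each component of $Z$. This gives a σ-field $\mathcal G$ and an independent standard Gaussian vector $g=(g_{ik})\in\mathbb R^D$, where $D=mn\le\varepsilon^{-1}$. The σ-field $\mathcal G$ contains $\mathcal Z_T$ and the history of $Z$ up to time $T-\delta$. So it suffices to prove (10) with $\mathcal G$ in place of $\mathcal Z_T$, and we may work on the event $\{\zeta>T-\delta\}\in\mathcal G$.

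For $x\in\mathbb R^D$, let $z^x$ be the path on $J$ obtained by substituting $x$ for $g$ in (8). It is polynomial in $x$, and derivatives involving two distinct coordinates of $x$ vanish. Write $P_{ik}(x_{ik})$ for the increment of its $i$-th component over $I_k$.

**Step 1: three overwhelming events.**

*(E1) At $x=g$, we have $\|\partial_x^\alpha z^x\|_{\gamma;J}\le1$ for every multi-index $\alpha$, including $\alpha=0$.*

Only $O(\varepsilon^{-1})$ of these paths are nonzero. By (K), each seminorm has $L^p$ norm at most $C_p\delta^{\min H_i-\gamma}$. Since $\delta$ is bounded by a constant times a fixed positive power of $\varepsilon$, Markov's inequality and a union bound show that (E1) is overwhelming.

*(E2) For each $i$, every run of $\lceil\varepsilon^{-1/2}\rceil$ consecutive indices contains some $k$ with $|P'_{ik}(g_{ik})|\ge\varepsilon^\theta$.*

The leading coefficient of $P'_{ik}$ is a positive constant times $\varepsilon^{H_i}$, and $\theta>H_i$. By (P), given $\mathcal G$, the indices fail independently, each with probability at most $\frac12$. If $q_i=1$ they never fail. So (E2) fails with probability at most $mn2^{-\varepsilon^{-1/2}}$. Note also that $n\ge\varepsilon^{-1/2}$, so such runs exist.

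*(E3) $Z$ is $h_j$-rough on $J$ for $0\le j<j_0$.*

Put $h=h_j$ and cover $J$ by $O(1/h)$ subintervals $I$ of length $h$. For a fixed unit vector $\nu$, choose $i$ with $|\nu_i|\ge m^{-1/2}$. Condition on the other components and apply (9) to the oscillation. This gives
$$\mathbb P(\|\nu\cdot Z\|_{0;I}\le2h^\theta)\le\exp\big(-\lfloor ch^{1-\theta/H_i}\rfloor\big).$$
Take a union bound over the intervals and over an $h$-net of the unit sphere. On (E1), replacing $\nu$ by a nearest net point changes the oscillation by at most $h^{1+\gamma}\le h^\theta$. So (E3) is overwhelming.

**Step 2: localization.** Multiply the fields by a compactly supported smooth function equal to 1 within distance 2 of $\operatorname{supp}\chi$. Let $\Xi(x)$ be the terminal value of the modified equation on $J$, driven by $z^x$ and started at $X_{T-\delta}$.

On (E1), every solution of the modified equation moves by at most $C\delta^\gamma<1$ on $J$. If $\Xi(g)\in\operatorname{supp}\chi$, the modified solution therefore solves the original equation, and $X_T=\Xi(g)$. If $T<\zeta$ and $X_T\in\operatorname{supp}\chi$, solve the modified equation backward from $X_T$; uniqueness again gives $X_T=\Xi(g)$.

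Up to an error $O(\varepsilon^N)$, we may thus replace the variable in (10) by $b(g)e^{\mathrm i|\xi|\Phi(g)}$, where
$$b=\chi\circ\Xi,\qquad\Phi=v\cdot\Xi.$$
In Steps 3 and 4, $X$ and the $V_i$ refer to the modified equation.

**Step 3: on (E1)–(E3), if $b(g)\neq0$ then $|\nabla\Phi(g)|\ge\varepsilon$.**

For a vector field $V$, put $y^V_s=v\cdot Y_sV(X_s)$. By (Y), the finitely many such functions used below are bounded in $C^\gamma(J)$. The chain rule gives
$$dy^V=y^{[V_0,V]}dt+\sum_{i=1}^m y^{[V_i,V]}dZ^i. \tag{12}$$
Let $s_k$ be the left endpoint of $I_k$. By (Y), (E1) and Young's inequality,
$$\partial_{ik}\Phi(g)=y^{V_i}_{s_k}P'_{ik}(g_{ik})+O(\varepsilon^{2\gamma}).$$

Suppose that $|\nabla\Phi(g)|<\varepsilon$. Then $|y_{s_k}^{V_i}|\le C\varepsilon^{1-\theta}$ at the indices given by (E2). Every point of $J$ is within $2\varepsilon^{1/2}$ of such an $s_k$. Hence
$$\sup_J|y^{V_i}|\le C(\varepsilon^{1-\theta}+\varepsilon^{\gamma/2})\le h_0\qquad(1\le i\le m).$$
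Apply Lemma 2 to (12) repeatedly, using (E3) and $h_j^\sigma=h_{j+1}\le\delta$ for $j<j_0$. We obtain $\sup_J|y^V|\le h_j$ for all $V\in\mathcal V_j$ and $j\le j_0$.

At $s=T$ the Jacobian is the identity, so $|v\cdot V(\Xi(g))|\le h_{j_0}<c_1$ for all $V\in\mathcal V_{j_0}$. By (11), $b(g)=0$.

**Step 4: integration by parts.** Condition on $\mathcal G$, and define
$$\Gamma=\Big\{x\in\mathbb R^D:\ \max_\alpha\|\partial^\alpha_x z^x\|_{\gamma;J}\le1,\ \ |\nabla\Phi(x)|\ge\varepsilon\Big\}.$$
Steps 1 and 3 show that for every $N$,
$$\mathbb P\big(b(g)\ne0,\ g\notin\Gamma\big)=O(\varepsilon^N). \tag{13}$$

Let $\Gamma_r$ be the closed $r$-neighbourhood of $\Gamma$ in the maximum norm. On $\Gamma_{2\varepsilon^3}$, Taylor's formula gives
$$\|\partial_x^\alpha z^x\|_{\gamma;J}\le1+CD\varepsilon^3\le2.$$
By (Y), each partial derivative of $\Phi$ or $b$ of order $j\ge1$ is bounded there by a deterministic constant $C_j$. Moving from $\Gamma$ by at most $2\varepsilon^3$ in each coordinate therefore changes $\nabla\Phi$ by at most $CD^{3/2}\varepsilon^3\le\varepsilon/2$. So $|\nabla\Phi|\ge\varepsilon/2$ on $\Gamma_{2\varepsilon^3}$.

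Each partial derivative of $|\nabla\Phi|^2$ is $O(D)$ on this set. Hence the components of $w=\nabla\Phi/|\nabla\Phi|^2$ satisfy
$$|\partial^\alpha w_l|\le C_{|\alpha|}\,\varepsilon^{-2-3|\alpha|}\quad\text{on }\Gamma_{2\varepsilon^3}.$$

Let $\Theta$ be the convolution of the indicator of $\Gamma_{\varepsilon^3}$ with a product of one-dimensional mollifiers of radius $\varepsilon^3$. Then $0\le\Theta\le1$, $\Theta=1$ on $\Gamma$, and $\Theta$ is supported in $\Gamma_{2\varepsilon^3}$. Also $|\partial^\alpha\Theta|\le C_{|\alpha|}\varepsilon^{-3|\alpha|}$, with constants independent of $D$.

Put $\mathcal Lf=\sum_{l=1}^D(x_l-\partial_l)(w_lf)$, and let $\mathbb E_g$ denote integration in $g$ alone. Gaussian integration by parts gives
$$\mathbb E_g\big[b\Theta e^{\mathrm i|\xi|\Phi}\big]=(\mathrm i|\xi|)^{-N}\,\mathbb E_g\big[e^{\mathrm i|\xi|\Phi}\mathcal L^N(b\Theta)\big].$$
The function $\mathcal L^N(b\Theta)$ is a sum of at most $C_ND^N$ terms. Each is a monomial of degree at most $N$, times $N$ components of $w$ and one factor $b\Theta$, with at most $N$ derivatives distributed over these factors. The right side is therefore bounded by
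$$C_N\,\varepsilon^{7N}\cdot\varepsilon^{-N}\cdot\varepsilon^{-2N}\cdot\varepsilon^{-3N}=C_N\varepsilon^N.$$
The contribution of $b(1-\Theta)$ is controlled by (13). Since $N$ is arbitrary, (10) follows.

### 4.3 Conclusion

*Part 1.* By (10), the Fourier transform of $\chi\mu_T$ decays faster than every power. So $\chi\mu_T$ has a smooth density for every $\chi$ as above.

*Part 2.* Apply (10) at a time $t\in(0,T)$. By Fubini's theorem, the conditional law of $X_t$ given $\mathcal Z_t$, multiplied by $\chi$, almost surely has an integrable Fourier transform. Using countably many $\chi$, this conditional law is almost surely absolutely continuous on $\mathcal U$.

On $\{T<\zeta\}$ we have $X_T=\Psi(X_t)$, where $\Psi$ is the flow from $t$ to $T$. It is a $\mathcal Z_t$-measurable diffeomorphism between open sets. If $A$ is Lebesgue-null, then so is $\Psi^{-1}(A)$. Hence
$$\mu_T(A)\le\mathbb P(t<\zeta,\ X_t\notin\mathcal U).$$
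The right side tends to 0 as $t\downarrow0$, because $x_0\in\mathcal U$.

*Part 3.* Here $X_T=2\arctan(e^{-Z_T})$, so $0<X_T\le2e^{-Z_T}$. Lemma 1 for the single interval $[0,T]$ gives $\mathbb E[Z_T\mid g_1]=aT^H\mathrm{He}_q(g_1)$. By Jensen's inequality,
$$\mathbb EX_T^{-p}\ge2^{-p}\,\mathbb E\exp\big(paT^H\mathrm{He}_q(g_1)\big).$$
This is infinite for large $p$ if $q=2$, and for every $p>0$ if $q\ge3$. A smooth density vanishing on $(-\infty,0)$ would make all these moments finite. A bounded density would make the moment with $p=\frac12$ finite. ∎

## 5. Proof of Theorem C

### 5.1 The lower bound

We find $b,M,C>0$ such that, for all integers $N\ge1$ and all $f$ with Lipschitz constant at most $b$,
$$\mathbb P(\|Z-f\|_{\gamma;[0,N]}\le M)\ge e^{-CN}. \tag{14}$$

This suffices. Given any Lipschitz $f$, put $f_N(t)=N^Hf(t/N)$. Its Lipschitz constant tends to 0 as $N\to\infty$. By self-similarity, $\|Z-f\|_{\gamma;[0,1]}$ has the law of $N^{\gamma-H}\|Z-f_N\|_{\gamma;[0,N]}$. Take $N=\lceil(M/\varepsilon)^{1/(H-\gamma)}\rceil$.

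To prove (14), we force the large scales of the noise to be small and then steer the path with the variables $g_k$. We may assume that $f$ is defined on $[0,\infty)$ and $f(0)=0$.

**Step 1: separating the scales.** For $R\ge1$, write $\kappa_s=\kappa_s^-+\kappa_s^+$, where $\kappa_s^-=\kappa_s1_{r\le R}$. The process $U_s=W(\kappa_s^+)$ is stationary and Gaussian, with smooth paths and variance $\tau^2=CR^{-\beta}$. Put
$$S^j_t=\mathcal I_j\Big(\int_0^t(\kappa_s^-)^{\otimes j}ds\Big)\qquad(0\le j\le q).$$
The supports of $\kappa^-$ and $\kappa^+$ are disjoint. Expanding the tensor power gives
$$Z_t-S_t^q=\sum_{j<q}\binom qj\int_0^t\tau^{q-j}\,\mathrm{He}_{q-j}(U_s/\tau)\,dS_s^j .$$
These are pathwise Stieltjes integrals. Their Riemann sums converge in $L^2$ to the corresponding multiple integrals, because $s\mapsto\kappa_s^+$ is continuous in $L^2$.

Each integrand is a homogeneous polynomial of positive degree in $(U_s,\tau)$. Let $I_k=[k-1,k]$ and $0<\eta\le1$. If $\tau\le\eta$ and $|U|,|U'|\le\eta$ on $I_k$, integration by parts gives
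$$\|Z-S^q\|_{\gamma;I_k}\le C\eta\sum_{j<q}\|S^j\|_{\gamma;I_k}. \tag{15}$$

Let $g_k=W(e_{I_k})$. The boxes defining the $e_{I_k}$ lie in $\{r\le R\}$, so the proof of Lemma 1 applies to each $S^j$. For $t\in I_k$ it gives
$$S_t^j-S^j_{k-1}=\sum_{l=0}^j\mathrm{He}_l(g_k)A_t^{j,k,l}.$$
Define
$$M_k=\sum_{j\le q}\sum_{l\le j}\|A^{j,k,l}\|_{\gamma;I_k},\qquad Q_k(x)=\sum_{l\le q}\mathrm{He}_l(x)A^{q,k,l}(I_k).$$
These have the following properties.

* $\mathbb EQ_k(x)=a\,\mathrm{He}_q(x)$.
* $\mathbb EM_k\le C_0$, with $C_0$ independent of $R$. This follows from orthogonality and (K), since $\mathbb ES^j(I)^2\le C|I|^{2-j\beta}\le C|I|^{2H}$ for $|I|\le1$.
* The sequence $(Q_k,M_k)$ is stationary. Its $k$-th term depends only on the noise in $[k-1-R,k]\times(0,R]$.
* The three families $(A^{j,k,l})$, $(g_k)$ and $U$ are independent.

The polynomial $\mathrm{He}_q$ takes both signs. Choose $x_+,x_-$ and $b>0$ with $\pm a\,\mathrm{He}_q(x_\pm)\ge4b$. If the conditions of (15) hold and $|g_k-x_\pm|\le\eta$, then
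$$|Z(I_k)-Q_k(x_\pm)|\le C_1\eta M_k,\qquad\|Z\|_{\gamma;I_k}\le C_1M_k, \tag{16}$$
with $C_1$ independent of $R$ and $\eta$. Fix $\eta$ so that $2C_0C_1\eta\le b$. Then fix $R$ so that $\tau\le\eta$.

**Step 2: a favourable event.** Group the indices into consecutive blocks of length $L$. Call a block *good* if its sums satisfy
$$\sum M_k\le2C_0L,\qquad\sum Q_k(x_+)\ge3bL,\qquad\sum Q_k(x_-)\le-3bL.$$
By the law of large numbers for finitely dependent sequences, we can fix $L\ge R$ so that a block is bad with probability at most $\frac18$.

The event that a block is bad is independent of the family of corresponding events for all non-neighbouring blocks. Since $\frac18=\frac12(1-\frac12)^2$, the Lovász local lemma [13], with all weights $\frac12$, shows that the first $n=\lceil N/L\rceil$ blocks are all good with probability at least $2^{-n}$.

Symmetric convex events are positively correlated under a centered Gaussian measure [23]. By stationarity,
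$$\mathbb P\big(|U|,|U'|\le\eta\text{ on }[0,nL]\big)\ge p_0^{nL},$$
where $p_0$ is the same probability for $[0,1]$. We have $p_0>0$, because a centered Gaussian measure on $C^1[0,1]$ charges every ball around 0. By independence, both events hold with probability at least $2^{-n}p_0^{nL}$.

**Step 3: steering.** Condition on $U$ and on all coefficient processes, and assume that both events of Step 2 hold. Reveal the $g_k$ block by block. If $Z-f\le0$ at the start of a block, require $|g_k-x_+|\le\eta$ throughout that block. Otherwise require $|g_k-x_-|\le\eta$ throughout it.

Each choice depends only on earlier $g_k$. So all the requirements hold with conditional probability at least $p_1^{nL}$, for a constant $p_1>0$.

Suppose they hold. By (16), the increment of $Z-f$ over each block has the chosen sign, because $3bL-2C_0C_1\eta L-bL>0$. The sum of $\|Z-f\|_{\gamma;I_k}$ over a block is at most $M_0=(2C_0C_1+b)L$.

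By induction, $|Z-f|\le M_0$ at block endpoints, and hence $|Z-f|\le2M_0$ on $[0,nL]$. Treating $|t-s|\le1$ and $|t-s|>1$ separately gives $\|Z-f\|_{\gamma;[0,nL]}\le4M_0$. This proves (14), and hence (4).

### 5.2 Chung's law

Put $\omega(t)=(t/\log\log(1/t))^H$. The bound (9) and the Borel–Cantelli lemma along $t=e^{-n}$ show that the liminf in (5) is bounded below by a positive constant.

For a set of scales $B\subset(0,\infty)$, define $Z^B$ using the kernel $\kappa_s1_{r\in B}$. Let $K_B$ be the integral in (7) restricted to $B$. Then
$$\mathbb E(Z-Z^B)(I)^2=q!\iint_{I^2}(K^q-K_B^q)(s-u)\,ds\,du. \tag{17}$$
The integrand is at most $qK^{q-1}(K-K_B)$. For every $R>0$, the scales $r\le R$ contribute at most $K(u)1_{|u|\le R}$ to $K(u)$, and the scales $r>R$ contribute at most $CR^{-\beta}$.

*The liminf is constant.* For $B=(0,R]$, (17) is at most $C_R|I|^{2H+\beta}$. By (K), $\sup_{[0,t]}|Z-Z^B|=o(\omega(t))$ almost surely. So, for every $R>0$, the liminf is determined by the noise on $\{r\le R\}$. Kolmogorov's zero–one law applies.

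*The liminf is finite.* Put $t_n=e^{-n^2}$ and $B_n=(t_ne^{-n},t_ne^n]$. These sets are disjoint, so the processes $Z^{B_n}$ are independent. Let
$$\Delta^n_s=t_n^{-H}(Z-Z^{B_n})_{t_ns}\qquad(0\le s\le1).$$
By (17) and scaling,
$$\mathbb E\Delta^n(I)^2\le\min\big(|I|^{2H},Ce^{-cn}\big)\le Ce^{-cn/2}|I|^H.$$
By (K), the probabilities $\mathbb P\big(\sup_{[0,t_n]}|Z-Z^{B_n}|>\omega(t_n)\big)$ are summable.

For a large constant $\lambda$, (4) gives $\mathbb P\big(\sup_{[0,t_n]}|Z|\le\lambda\omega(t_n)\big)\ge1/n$ for all large $n$. The independent events $\{\sup_{[0,t_n]}|Z^{B_n}|\le(\lambda+1)\omega(t_n)\}$ therefore occur infinitely often. Hence the liminf is at most $\lambda+2$. ∎

## 6. Proof of Theorem D

Let $D$ now denote the Malliavin derivative. Apply Lemma 1 to $n$ equal subintervals of $[0,1]$. Bessel's inequality gives $\|DZ_1\|^2\ge\sum_kP_k'(g_k)^2$. By (P) and conditional independence,
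$$\mathbb P(\|DZ_1\|\le\varepsilon)\le C_n\varepsilon^{n/q}\qquad(0<\varepsilon\le1).$$
So $\|DZ_t\|$ has all negative moments, a fact first proved in [21]. By scaling, the bounds are uniform for $t\in[t_0,t_1]$. We now return to the representation (1).

Since $q\beta<1$,
$$\mathbb E(\Lambda_t^j)^2=C\iint_{[0,t]^2}(uv)^{-j\beta}|u-v|^{-(q-j)\beta}\,du\,dv=C't^{2-(q+j)\beta}<\infty. \tag{18}$$
Each $\Lambda_t^j$ lies in a fixed chaos. All its Malliavin–Sobolev norms are therefore bounded on $[t_0,t_1]$.

**Schwartz functions.** Let $F$ and $h$ be Schwartz functions, and put $\mathcal E=\exp(\mathcal I_1(h)-\|h\|_2^2/2)$. The $S$-transform of $F(Z_t)$ at $h$ is $u(t)=\mathbb E[F(Z_t)\mathcal E]$. Since $2H>1$, Taylor's formula and Malliavin duality give
$$u(t+\varepsilon)-u(t)=\lim_{\delta\downarrow0}\int_t^{t+\varepsilon}\mathbb E\big\langle D^q(F'(Z_t)\mathcal E),(\kappa_s^{\circ,\delta})^{\otimes q}\big\rangle\,ds+o(\varepsilon),$$
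where $\kappa_s^{\circ,\delta}=\delta^{-1}\int_s^{s+\delta}\kappa_v^\circ\,dv$. For $s\ge t$,
$$\big\langle D^jZ_t,(\kappa_s^{\circ,\delta})^{\otimes j}\big\rangle=\frac{q!}{(q-j)!}\int_0^t\langle\kappa_s^{\circ,\delta},\kappa_r^\circ\rangle^j\,dZ_r^{(q-j)}.$$
Here $0\le\langle\kappa_s^{\circ,\delta},\kappa_r^\circ\rangle\le K(t-r)$. By (18), dominated convergence and hypercontractivity, this variable tends to $\Lambda_t^j$ in every $L^p$ as $\delta\downarrow0$ and $s\downarrow t$.

Use $D\mathcal E=h\mathcal E$ together with the formulas of Leibniz and Faà di Bruno. The right derivative of $u$ at $t$ equals
$$\sum_{j=0}^q\binom qj\Big(\int\kappa_t^\circ h\Big)^{q-j}\sum_{\pi\in\Pi_j}\mathbb E\Big[\mathcal E\,F^{(1+|\pi|)}(Z_t)\prod_{B\in\pi}\Lambda_t^{|B|}\Big].$$
This is bounded on $[t_0,t_1]$, because $|\int\kappa_t^\circ h|\le C(\|h\|_\infty+\|h\|_1)$. A continuous function with a bounded right derivative is the integral of that derivative. This proves the $S$-transform of (6) for Schwartz $F$.

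**Tempered distributions.** We use Watanabe's theorem [14, Ch. V, §9]. Let $\mathcal S_{-2r}$ be the completion of the Schwartz space under $\|(1+x^2-\partial_x^2)^{-r}F\|_\infty$. The union of these spaces is $\mathcal S'(\mathbb R)$. If $G\in\mathbb D^\infty$ and $\|DG\|$ has all negative moments, then $F\mapsto F(G)$ extends to a bounded map $\mathcal S_{-2r}\to\mathbb D^{-2r,4}$. Its norm is controlled by finitely many Sobolev norms of $G$ and negative moments of $\|DG\|$.

Given $F\in\mathcal S'(\mathbb R)$, choose Schwartz functions $F_n$ and $r$ such that $F_n^{(l)}\to F^{(l)}$ in $\mathcal S_{-2r}$ for $0\le l\le q+1$. Then
$$F_n^{(l)}(Z_t)\prod_B\Lambda_t^{|B|}\longrightarrow F^{(l)}(Z_t)\prod_B\Lambda_t^{|B|}\quad\text{in }\mathbb D^{-2r,2},$$
boundedly and uniformly for $t\in[t_0,t_1]$.

The chaos expansion of $\mathcal E$ gives $|S\Psi(h)|\le C_r\|\Psi\|_{\mathbb D^{-2r,2}}\,e^{\|h\|_2^2}$. Hence the integrands in (6) satisfy the $(S)^*$-integrability criterion [1, Theorem 3.9], and the identity of $S$-transforms passes to the limit. Injectivity of the $S$-transform proves (6). ∎
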